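# Disjoint couplings of random walks and Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two simple random walks on $\mathbb Z^3$ can be coupled so that, with positive probability, their traces are disjoint. This settles the case left open by Benjamini and Kozma. More generally, on any graph of bounded degree such a coupling exists unless some vertex is visited almost surely by both walks. The reason is that two random interlacements of small intensity can always be coupled to be disjoint. We also prove that countably many Brownian motions in $\mathbb R^3$ can be coupled so that their paths are almost surely pairwise disjoint.

## 1. Introduction

Can two random walks be coupled so that, with positive probability, they never visit a common vertex, even at different times?

**Previous results.** On $\mathbb Z^d$ this is impossible for $d\le2$. Independent walks do it for $d\ge5$, but intersect infinitely often for $d\le4$ [ET]. Benjamini and Kozma [BK] proved that a coupling exists on $\mathbb Z^4$. They used Hall's theorem and the fact that, in four dimensions, the probability of an intersection on a given scale tends to zero. This fails in three dimensions, a case they left open. They also asked whether some transient graph admits no such coupling, and whether on some transient graph the trace almost surely contains a cutset separating the starting point from infinity.

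To my knowledge, theirs is the best previous result. I know of none for Brownian motion in $\mathbb R^3$, where independent paths intersect almost surely [DEK]. Avoidance couplings [AHMWW] and shy couplings [BBC] only forbid meetings at equal times.

**New results.** Graphs are simple and connected.

**Theorem 1.** *Let $G$ be a graph of bounded degree and let $x,y$ be vertices.*

*(a) Simple random walks from $x$ and $y$ can be coupled so that their traces are disjoint with positive probability if and only if there is no vertex that both walks visit with probability one.*

*(b) If $G$ is transient, the walks can be coupled so that their traces have finite intersection almost surely.*

In particular, a coupling as in (a) exists for all $x\ne y$ in $\mathbb Z^3$, and in every transient vertex-transitive graph. Indeed, hitting probabilities on such a graph are symmetric, so no vertex except the starting point is visited almost surely.

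Taking $x=y$ in (b) answers the cutset question, up to local obstructions such as a cut vertex. On a transient graph of bounded degree, almost surely some path from $x$ to infinity meets the trace only finitely often. So the trace does not contain infinitely many disjoint cutsets.

The degree bound cannot be dropped. In the ladder $\mathbb N\times\{0,1\}$, replace the $n$th rung and the two edges following it by $2^n$ parallel paths of length two each. The graph is transient, and no vertex except the starting point is visited almost surely. Yet the walk visits both ends of infinitely many rungs, and each such pair is a cutset.

**Theorem 2.** *Let $x_1,x_2,\ldots\in\mathbb R^3$, not necessarily distinct. There are Brownian motions $W^i$ started at $x_i$, defined on one probability space, such that almost surely the sets $W^i((0,\infty))$ are pairwise disjoint.*

Theorem 1 follows from a statement at positive density.

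**Theorem 3.** *For every $\Delta$ there is $u=u(\Delta)>0$ such that, on every transient graph with degrees at most $\Delta$, two random interlacements at level $u$ can be coupled to be almost surely disjoint.*

**Method.** Let $\psi$ be a Gaussian free field with mean $a=\sqrt{2u}$. Lupu's isomorphism places an interlacement inside $\{\psi>0\}$. Since $2a-\psi$ has the law of $\psi$, a second interlacement fits inside $\{\psi<2a\}$. They can meet only where $0<\psi<2a$.

In Section 3 we assign each such vertex to one of the two sides. The loss is paid for by the gap between positivity along edges and positivity at vertices. Drewitz, Prévost and Rodriguez [DPR] used that gap to show that sign clusters percolate. Our vertex-by-vertex comparison is in the spirit of Aizenman and Grimmett [AG].

For Brownian motion, near misses must be excluded too. This needs a separate argument, given in Section 5.

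## 2. Notation and quoted results

Let $G=(V,E)$ be transient, and let $P_v$ be the law of simple random walk from $v$. Let $g(v,w)$ be the expected number of visits to $w$ under $P_v$, divided by $\deg w$. For finite $K$ and $v\in K$, put $e_K(v)=\deg(v)P_v(\text{no return to }K)$, and let $\operatorname{cap}K=\sum_v e_K(v)$. Then

$$P_x(\text{hit }K)=\sum_v g(x,v)e_K(v).\tag{1}$$

The random interlacement at level $u$ [Sz1, Te] is a Poisson process of doubly infinite trajectories. The trajectories that hit $K$, followed from their first entrance, form a Poisson process with intensity $u\sum_v e_K(v)P_v$. We write $\mathcal I$ for the set of visited vertices.

Put $\mathcal E(f)=\sum_{\{v,w\}\in E}(f_v-f_w)^2$, and write $\mathcal E(\cdot,\cdot)$ for the bilinear form. The Gaussian free field is the centred Gaussian field with covariance $g$. Its *cable* version is obtained by interpolating along the edges with independent standard Brownian bridges. We write $\preceq$ for stochastic domination of random sets. Throughout, $a=\sqrt{2u}$.

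Facts A and B are Lupu's cable versions of the isomorphism theorems of [EKMRS] and [Sz2].

**Fact A** ([Lu]; see [LST, §§2.3, 2.5]). Let $\Lambda\subset V$ be finite. For each edge $\{v,w\}$ with $v\notin\Lambda$ and $w\in\Lambda$, run a Poisson$(u)$ number of independent walks from $w$ until they leave $\Lambda$. Let $\mathcal I_\Lambda\subset\Lambda$ be the set they visit.

Let $\psi$ equal $a$ outside $\Lambda$ and have density proportional to $e^{-\mathcal E(\psi)/2}$ on $\mathbb R^\Lambda$. Given $\psi$, open each edge $\{v,w\}$ independently with probability $1-e^{-2\psi_v^+\psi_w^+}$. Then $\mathcal I_\Lambda$ is dominated by the set of vertices of $\Lambda$ joined to $V\setminus\Lambda$ by open edges.

**Fact B** ([Lu, Proposition 6.3 and the proof of Theorem 3]). On the cable graph of $\mathbb Z^3$ one can couple an interlacement at level $u$, a free field $\varphi$ independent of it, and a field $\psi$, so that $\psi-a$ is a free field and $\psi^2=\varphi^2+2\ell$. Here $\ell$ is the occupation field of the cable interlacement, which is positive on every traversed edge. Moreover $\psi>0$ wherever $\ell>0$.

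A *cluster* will mean the vertex set of a connected component of $\{\varphi\ne0\}$ in the cable graph.

**Fact C.** The components of $\{\varphi\neq0\}$ are those of a Poisson loop soup [Lu, Proposition 2.1]. In $\mathbb Z^3$, for $R\ge r\ge1$, the probability that some cluster meets both the ball $B(z,r)$ and the complement of $B(z,R)$ is at most $C(r/R)^{1/2}$ [CD, Theorem 1.2].

We use the following observation twice.

**Exhaustion.** Let $\mu,\nu$ be probability measures. Suppose that from any nonzero $\mu'\le\mu$ and $\nu'\le\nu$ one can subtract a pair of measures of equal positive mass having a given property. Then $(\mu,\nu)$ is a countable sum of such pairs.

To see this, subtract at each step at least half the supremum of the possible masses. The subtracted masses tend to zero. Hence nothing can be subtracted from the limiting remainder, which therefore vanishes.

## 3. Two disjoint interlacements

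Fix a finite set $\Lambda$ and let $\psi$ be as in Fact A. Let $\sigma(t)=1/(1+e^{-t})$. For $z\in\Lambda$ define

$$T_z=\sum_{w\sim z}\psi_w^+,\qquad N_z=\sum_{w\sim z}\psi_w^-,$$

$$p_z=\mathbf 1_{\{\psi_z>0\}}\big(1-2^{-\Delta}e^{-2\psi_zT_z}\big),$$

$$q_z=\mathbf 1_{\{\psi_z\ge2a\}}+\mathbf 1_{\{0<\psi_z<2a\}}\,\sigma\Big(\sum_{w\sim z}(\psi_w-a)\Big).$$

The function $q_z$ has the symmetry

$$q_z(2a-\psi)=1-q_z(\psi).\tag{2}$$

Let $(U_z)$ be independent uniform variables on $[0,1]$, independent of $\psi$. For $H\subset\Lambda$ put

$$\omega_H=\{z\in H:U_z<q_z\}\cup\{z\in\Lambda\setminus H:U_z<p_z\}.$$

For $\omega\subset\Lambda$, let $\mathcal C(\omega)$ be the set of vertices of $\omega$ joined to $V\setminus\Lambda$ through $\omega$.

**Lemma 4.** $\mathcal I_\Lambda\preceq\mathcal C(\omega_\emptyset)$.

*Proof.* Given $\psi$, cut each half-edge $(z,w)$ with $z\in\Lambda$ independently with probability $\frac12e^{-2\psi_z^+\psi_w^+}$. The probability that an edge has a cut half is at most its probability of being closed in Fact A. So we may couple the two procedures so that no open edge has a cut half.

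Every vertex $z\in\Lambda$ on an open path then has $\psi_z>0$ and an uncut half-edge. Given $\psi$, these events are independent over $z$. Their probabilities are $\mathbf 1_{\{\psi_z>0\}}(1-2^{-\deg z}e^{-2\psi_zT_z})\le p_z$. ∎

**Proposition 5.** *There is $a=a(\Delta)>0$ such that $\mathcal C(\omega_H)\preceq\mathcal C(\omega_{H\cup\{z\}})$ for all finite $\Lambda$, all $H\subset\Lambda$ and all $z\in\Lambda\setminus H$.*

*Proof.* **Step 1: conditioning.** Let $F$ be an increasing function of subsets of $\Lambda$. Put $\omega=\omega_H\setminus\{z\}$ and

$$D=F(\mathcal C(\omega\cup\{z\}))-F(\mathcal C(\omega))\ge0.$$

After integrating out $U_z$, we must show that $\mathbb E[(q_z-p_z)D]\ge0$.

Let $S=\mathcal C(\{v\in\Lambda:\psi_v>0\})$. If $\psi_z\le0$, then $p_z=q_z=0$. If $\psi_z>0$ and $z\notin S$, then $D=0$. If $z\in S$, then $D$ is determined by $\omega\cap S$.

We therefore condition on a value of $S$ containing $z$, on $\psi|_{S\setminus\{z\}}$, and on $\omega\cap S$. For the rest of the proof, $\mathbb E$ denotes this conditional expectation. It suffices to show that $\mathbb E[q_z-p_z]\ge0$.

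Let $\partial S$ be the set of vertices of $\Lambda\setminus S$ with a neighbour in $S\cup(V\setminus\Lambda)$. The remaining variables $s=\psi_z$ and $\zeta=\psi|_{\Lambda\setminus S}$ have density

$$f(s,\zeta)\ \propto\ e^{-\mathcal E(\psi)/2}\,\mathbf 1_{\{s>0\}}\,\mathbf 1_{\{\zeta\le0\text{ on }\partial S\}}\prod_{w\in S\setminus\{z\}}\lambda_w .$$

Here $\lambda_w$ is the probability, given $\psi$, of the observed state of $w$. It is one of

$$1,\qquad 2^{-\Delta}e^{-2\psi_wT_w},\qquad 1-2^{-\Delta}e^{-2\psi_wT_w},\qquad \sigma\Big(\pm\sum_{v\sim w}(\psi_v-a)\Big).$$

Every neighbour of $S$ in $\Lambda\setminus S$ lies in $\partial S$, where $\psi^+=0$. So $T_w$ does not depend on $\zeta$ for $w\in S$, and $T:=T_z$ is a constant. Since $|(\log\sigma)'|\le1$, the following hold on the support of $f$:

- The function $\log\prod_w\lambda_w$ depends on $\zeta$ only through $\zeta|_{\partial S}$. Its derivative in each of these coordinates has absolute value at most $\Delta$.
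- Its derivative in $s$ is at least $-2T-\Delta$.

Write $N=N_z$. The Gaussian factor contributes $T-N-s\deg z$ to $\partial_s\log f$. Hence

$$\partial_s\log f\ge-T-N-2\Delta\qquad(0<s\le1).\tag{3}$$

**Step 2: the field on $\partial S$ is not very negative.** We claim that, for every $s>0$,

$$\mathbb E[e^N\mid s]\le M,\tag{4}$$

where $M\ge1$ depends only on $\Delta$.

Fix $s$ and integrate out the field on $O=\Lambda\setminus(S\cup\partial S)$. This is the usual network reduction. It replaces $\mathcal E(\psi)$ by $\sum c_{vw}(\psi_v-\psi_w)^2$, summed over unordered pairs in $V\setminus O$. The conductance $c_{vw}$ is $\deg v$ times the probability that the walk from $v$ next visits $V\setminus O$ at $w$. In particular,

$$c_{vw}\ge\mathbf 1_{\{v\sim w\}},\qquad c_v:=\sum_{w\ne v}c_{vw}\le\Delta .$$

For $v\in\partial S$, put $y_v=-\psi_v\ge0$ and

$$m_v=c_v^{-1}\sum_{w\in\partial S\setminus\{v\}}c_{vw}y_w .$$

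The vertex $v$ has a neighbour in $S\cup(V\setminus\Lambda)$. Therefore $c_v\ge1$, and the coefficients in $m_v$ sum to at most $1-1/\Delta$.

Condition on the other $y_w$. Since $\psi>0$ on $S\cup(V\setminus\Lambda)$, the log-density of $y_v$ has derivative at most $-c_v(y_v-m_v)+\Delta$. For $y_v\ge m_v+\Delta$, this is at most $-(y_v-m_v-\Delta)$. So $(y_v-m_v-\Delta)^+$ is stochastically dominated by the absolute value of a standard normal variable, whose $L^k$ norm is at most $\sqrt k$. Thus

$$\|y_v\|_k\le(1-1/\Delta)\max_{w\in\partial S}\|y_w\|_k+\Delta+\sqrt k .$$

All these norms are finite, because the density is a Gaussian times a bounded function. It follows that $\|y_v\|_k\le\Delta(\Delta+\sqrt k)$, and so $\|N\|_k\le\Delta^2(\Delta+\sqrt k)$. Summing the exponential series gives (4).

**Step 3: the gain exceeds the loss.** Let $\rho$ be the marginal density of $s$. By (3),

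$$f(s',\zeta)\ge f(s,\zeta)\,e^{-s'T-N-2\Delta}\qquad(0<s<s'\le1).$$

By (4) and Jensen's inequality, $\mathbb E[e^{-N}\mid s]\ge1/M$. Integrating over $\zeta$ therefore gives

$$\rho(s')\ge M^{-1}e^{-s'T-2\Delta}\rho(s).\tag{5}$$

Suppose $a\le1/12$, and put $\rho^*=\sup_{0<s<2a}\rho(s)$. This is finite by (5).

On $\{s\ge2a\}$ we have $q_z-p_z=2^{-\Delta}e^{-2sT}$. Keeping only $s\in[1/6,1/3]$ and using (5),

$$\mathbb E[q_z-p_z;\,s\ge2a]\ge\tfrac16\,2^{-\Delta}e^{-2\Delta}M^{-1}\,e^{-T}\rho^*.$$

On $\{s<2a\}$ we have $p_z-q_z\le1-q_z\le e^{-T+N+\Delta}$. By (4),

$$\mathbb E[p_z-q_z;\,s<2a]\le2a\,e^{\Delta}M\,e^{-T}\rho^*.$$

So $a=\frac1{12}2^{-\Delta}e^{-3\Delta}M^{-2}$ works. ∎

**Proof of Theorem 3.** Take $a$ from Proposition 5 and $u=a^2/2$. Start from Lemma 4 and add vertices to $H$ one at a time. This gives $\mathcal I_\Lambda\preceq\omega_\Lambda$. Since $2a-\psi$ has the law of $\psi$, (2) shows that $\omega_\Lambda$ has the same law as $\Lambda\setminus\omega_\Lambda$.

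For $K\subset\Lambda$, reversibility gives

$$\mathbb P(\mathcal I_\Lambda\cap K=\emptyset)=\exp\Big(-u\sum_{v\in K}\deg(v)P_v(\text{leave }\Lambda\text{ before returning to }K)\Big).$$

This tends to $e^{-u\operatorname{cap}K}$ as $\Lambda\uparrow V$, so $\mathcal I_\Lambda$ converges in law to $\mathcal I$. Take a subsequential limit of monotone couplings of $\mathcal I_\Lambda$ and $\omega_\Lambda$. We obtain $\mathcal I\subset R$, where the random set $R$ has the same law as $V\setminus R$.

Using the same conditional law, sample a copy $\mathcal I'\subset V\setminus R$. Finally, sample the trajectories of each interlacement given its trace. ∎

## 4. Proof of Theorem 1

The condition in (a) is clearly necessary. It implies that $x\neq y$ and that $G$ is transient. So we assume transience throughout.

A *ray* is an infinite nearest-neighbour path that visits each vertex finitely often. A random ray is *regular* if its law is absolutely continuous with respect to $\sum_vP_v$. Regularity is preserved by conditioning on an event of positive probability. It is also preserved by choosing among countably many regular rays, and by replacing an initial segment with another finite path. These choices may be made in any measurable way: there are countably many of them, and each fixed choice preserves regularity by the Markov property.

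**Lemma 6.** *Let $A,A'$ be measurable sets of rays from $x$ and $y$, with $P_x(A)>0$ and $P_y(A')>0$. There are regular rays $\alpha\in A$ and $\beta\in A'$ whose traces have finite intersection.*

*Proof.* Let $\bar A$ be the set of rays that can be turned into an element of $A$ by replacing an initial segment. We first show that the interlacement almost surely has a trajectory whose forward part lies in $\bar A$.

Put $h(v)=P_v(\bar A)$, and let $X$ be the walk from $x$. Almost surely $h(X_n)\to\mathbf 1_{\bar A}$, by Lévy's zero-one law, and $g(x,X_n)\to0$, by transience. So for every $\varepsilon>0$ there is a finite set

$$K\subset\{h>1/2\}\cap\{g(x,\cdot)<\varepsilon\}$$

that $X$ hits with probability at least $P_x(A)/2$. By (1), $\operatorname{cap}K\ge P_x(A)/(2\varepsilon)$. The number of trajectories that hit $K$ and have forward part in $\bar A$ is Poisson with mean at least $u\operatorname{cap}(K)/2$. Letting $\varepsilon\to0$ proves the claim.

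Now take the two interlacements of Theorem 3. Choose such a trajectory for $A$ in the first and for $A'$ in the second, and replace their initial segments. ∎

**Part (b).** Let $\mu'=fP_x$ and $\nu'=f'P_y$ be nonzero. Apply Lemma 6 to $\{f>0\}$ and $\{f'>0\}$. The laws of $\alpha$ and $\beta$ then have densities with respect to $\mu'$ and $\nu'$.

Restrict the joint law to the event that both densities are at most $C$, and divide by $C$. For large $C$ this is a nonzero measure on pairs with finite intersection, whose marginals are at most $\mu'$ and $\nu'$. Exhaustion proves (b).

**Part (a).** It suffices to find disjoint regular rays from $x$ and $y$. The truncation above then gives a nonzero measure on disjoint pairs with marginals at most $P_x$ and $P_y$, and the remainders can be coupled arbitrarily.

Call $(\alpha,\beta)$ *admissible* if these are regular rays from $x$ and $y$ with finite intersection. Call $v$ a *bottleneck* of the pair if, for all large $n$, every path from $\{x,y\}$ to $\alpha[n,\infty)\cup\beta[n,\infty)$ contains $v$. A bottleneck lies on both rays.

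Suppose first that some admissible pair has no bottleneck with positive probability, and condition on this event. Choose $n$ so that $\alpha[n,\infty)$ misses $\beta$ and $x$, while $\beta[n,\infty)$ misses $\alpha$ and $y$. Contract each of these two tails to a vertex.

A single vertex separating $\{x,y\}$ from the two contracted vertices would lie on the images of both rays. It would therefore be an uncontracted vertex, and hence a bottleneck. By Menger's theorem, there are two disjoint paths from $\{x,y\}$ to the two tails. Continuing them along the tails gives disjoint regular rays from $x$ and $y$.

Suppose instead that every admissible pair almost surely has a bottleneck. Consider the vertices that are bottlenecks of some admissible pair with positive probability. Choose one, $v$, minimising $d(x,v)+d(y,v)$, and condition the corresponding pair $(\alpha,\beta)$ on having $v$ as a bottleneck.

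By hypothesis one of the walks, say the one from $x$, avoids $v$ with positive probability. Let $\alpha'$ be that walk conditioned to avoid $v$. A tail of $\beta$ lies in a component $D$ of $G-v$ that does not contain $x$, whereas $\alpha'$ stays in the component of $x$. So $(\alpha',\beta)$ is admissible and has a bottleneck $v'$.

Since $v'$ lies on $\alpha'$, it is outside $D\cup\{v\}$. Every path from $x$ or $y$ to $v$ can be continued inside $D$ to any tail of $\beta$, and so must contain $v'$. Hence $v'$ is strictly closer than $v$ to both $x$ and $y$. This contradicts the choice of $v$. ∎

## 5. Keeping a distance in $\mathbb Z^3$

Let $n$ be large and $u=(\log n)/n$. Take $\mathcal I,\varphi,\psi$ from Fact B. Since $2a-\psi$ has the law of $\psi$, we can sample a second interlacement $\mathcal I'$ at level $u$ whose traversed edges lie in $\{\psi<2a\}$.

**Proposition 7.** *With probability tending to one,*

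$$\operatorname{dist}\big(\mathcal I\cap B(0,n\log n),\ \mathcal I'\big)>n^{2/3}.$$

On a component of $\{\psi<0\}$ we have $\ell=0$ and $|\varphi|=|\psi|$. On its boundary, $\varphi=0$. Therefore

$$\text{every component of }\{\psi<0\}\text{ is a component of }\{\varphi\ne0\}\text{ and misses }\mathcal I.\tag{6}$$

We will show that, on most scales, $\mathcal I'$ is accompanied by such components. But $\mathcal I$ is independent of $\varphi$, and a walk is unlikely to approach them on so many scales without hitting one.

We use the following standard estimates in $\mathbb Z^3$ [LL]. We have $g(x,y)\asymp(1+|x-y|)^{-1}$ and $\operatorname{cap}B(z,r)\asymp r$. For any $x_1,\dots,x_t\in K$,

$$\operatorname{cap}K\ge t^2\Big/\sum_{i,j}g(x_i,x_j).\tag{7}$$

If $K\subset B(z,3r)$ and $x\in B(z,3r)$, then

$$P_x(\text{hit }K\text{ before leaving }B(z,8r))\ge c\operatorname{cap}(K)/r.\tag{8}$$

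**Lemma 8.** *For large $r$, the number of clusters of diameter at least $r/2$ meeting $B(z,4r)$ exceeds $t$ with probability at most $Ce^{-ct}$.*

*Proof.* By Fact C, there is a constant $\lambda$ such that, for every $s\ge1$, some cluster crosses from $B(x,s)$ to the complement of $B(x,\lambda s)$ with probability at most $1/2$.

Reveal the clusters of the vertices of $B(x,s)$ one at a time. Given the revealed components, the remaining loops form a loop soup in their complement, which is dominated by the full soup. So there are at least $i$ crossing clusters with probability at most $2^{-i}$.

Now cover $B(z,4r)$ by a bounded number of balls of radius $s=r/(5\lambda)$. ∎

The next lemma is a version of Lawler's estimate on the hittability of a random walk path [La].

**Lemma 9.** *There is $\delta\in(0,1)$ such that the following holds for all large $r$ and $L$. Let $Y$ be a walk started in $B(z,30r)$ and stopped on leaving $B(z,Lr)$. With probability at least $1-L^{-16}$, its trace has this property: a second walk, started anywhere in $B(z,30r)$ and stopped in the same way, misses it with probability at most $L^{-\delta}$.*

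*Proof.* Put $I=\lfloor\log_8(L/30)\rfloor$ and $\rho_i=30r\cdot8^i$. For $0\le i<I$, let $Y^i$ be the piece of $Y$ between its exits from $B(z,\rho_i)$ and $B(z,2\rho_i)$.

For every $\varepsilon>0$ there is $b>0$ such that, given the past, $\operatorname{cap}Y^i\ge b\rho_i$ with probability at least $1-\varepsilon$. Indeed, $Y^i$ lasts at least $t=\lceil c(\varepsilon)\rho_i^2\rceil$ steps with probability at least $1-\varepsilon/2$. For $t$ consecutive positions of a walk, the denominator in (7) has mean $O(t^{3/2})$, so Markov's inequality applies.

The capacity bound fails for more than half of the indices with probability at most $2^I\varepsilon^{I/2}$. This is at most $L^{-16}$ if $\varepsilon$ is a small enough constant. Otherwise, apply (8) to the second walk between its exits from $B(z,\rho_i)$ and $B(z,\rho_{i+1})$. It misses $Y$ with probability at most $(1-cb)^{I/2}\le L^{-\delta}$. ∎

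**Proof of Proposition 7.** Fix the constants

$$\eta=\delta/100,\qquad m=\lceil4/\eta\rceil,\qquad k=4\lceil6m/\delta\rceil .$$

Put $r_0=\lceil n^{2/3}\rceil$, $L=\lceil n^{(1/3-\eta)/k}\rceil$ and $r_j=r_0L^j$. Then $r_k=n^{1-\eta+o(1)}$ and $L^k\ge n^{1/4}$.

A *$j$-cube* is a set $r_jx+[0,r_j)^3$ with $x\in\mathbb Z^3$. Let $\mathcal Q$ be the set of $0$-cubes meeting $B(0,n\log n)$, so that $|\mathcal Q|=n^{1+o(1)}$. Let $z_Q$ be the lowest corner of $Q$.

Fix a centre $z$ and $0\le j<k$. A *$j$-crossing* is a lattice path in

$$\mathbb A_j=\{x:10r_j\le|x-z|\le2r_{j+1}\}$$

that starts in $B(z,30r_j)$ and ends outside $B(z,r_{j+1})$. It is *thick* if it has the property in Lemma 9 with $r=r_j$.

For a walk started in $B(z,3r_0)$, *stage $j$* ends at its first exit from $B(z,r_{j+1})$. It begins when stage $j-1$ ends, or at time zero if $j=0$.

**Step 1: crossings in $\{\psi<2a\}$.** Consider a walk started in $B(z,3r_0)$. During stage $j$, mark the successive times at which it completes a passage from $B(z,10r_j)$ to the complement of $B(z,20r_j)$. These are stopping times. Their expected number is bounded, since after each one the walk has probability at least $c$ of never returning to $B(z,10r_j)$.

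The part of the stage after the last marked time is a $j$-crossing. Apply Lemma 9 at each marked time and take a union bound. Given the earlier stages, this crossing is thick with probability at least $1-CL^{-16}$. So fewer than $k/2$ stages contain a thick crossing with probability at most

$$2^k(CL^{-16})^{k/2}=O(n^{-2}).$$

Call $Q\in\mathcal Q$ *close* if $\mathcal I'$ meets $B(z_Q,3r_0)$. It suffices to show that $\mathcal I\cap B(0,n\log n)$ meets no close cube. The expected number of trajectories hitting $B(z_Q,3r_0)$ is $o(1)$. Hence, with probability $1-o(1)$, the following holds around $z_Q$ for every close $Q$: the set $\{\psi<2a\}$ contains a $j$-crossing for every $j$, and a thick one for at least $k/2$ values of $j$.

**Step 2: lowering the level from $2a$ to $0$.** Fix $z$. For each $j$, let $\Gamma_j$ be a deterministic family of $j$-crossings, and put

$$\theta_j(\psi)=\min_{\gamma\in\Gamma_j}\max_\gamma\psi .$$

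The maximum includes the interiors of the edges of $\gamma$, and $\min\emptyset=\infty$.

Choose $\chi_j$ equal to $1$ on $\mathbb A_j$, zero outside $\{5r_j<|x-z|<4r_{j+1}\}$, and with $\mathcal E(\chi_j)\le Cr_{j+1}$. Extend it linearly along edges. The supports are separated, so the $\chi_j$ are $\mathcal E$-orthogonal.

The variables $\xi_j=\mathcal E(\psi,\chi_j)/\mathcal E(\chi_j)$ are therefore independent Gaussians with variances $1/\mathcal E(\chi_j)$. They are independent of $\psi^\circ=\psi-\sum_j\xi_j\chi_j$, and

$$\theta_j(\psi)=\xi_j+\theta_j(\psi^\circ).$$

Condition on $\psi^\circ$. For every set $J$ of $m$ indices we get

$$\mathbb P\big(0\le\theta_j(\psi)<2a\text{ for all }j\in J\big)\le(Ca\sqrt{r_k})^m\le n^{-2+o(1)}.$$

Apply this to the families of all crossings and to the families of thick crossings. Take a union bound over $J$ and $Q$, and use Step 1 and (6). With probability $1-o(1)$, every close cube $Q$ satisfies:

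(i) For all but at most $m$ values of $j$, some cluster disjoint from $\mathcal I$ contains a $j$-crossing around $z_Q$.

(ii) For at least $k/4$ values of $j$, some cluster disjoint from $\mathcal I$ contains a thick $j$-crossing around $z_Q$.

For (ii) we used $k/2-m\ge k/4$.

**Step 3: few visited cubes can satisfy (i).** Call a cluster *$j$-large* if its diameter is at least $r_{j+1}/2$. Any cluster containing a $j$-crossing is $j$-large. By Lemma 8, with probability $1-o(1)$, for all $j<k$ and all $z\in B(0,2n\log n)$,

$$\#\{j\text{-large clusters meeting }B(z,4r_{j+1})\}\le\log^2n.\tag{9}$$

Fix such a $\varphi$. The trajectories of $\mathcal I$ that hit $B(0,n\log n)$, followed from their first entrance, are simple random walks independent of $\varphi$. Their expected number is $O(\log^2n)$. Let $X$ be one such walk. It suffices to bound by $n^{-c}$ the probability that $X$ visits a cube of $\mathcal Q$ satisfying (i) and (ii), with $\mathcal I$ replaced by the trace of $X$.

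Call a time $t$ *$j$-fresh* if some $j$-large cluster is within distance $40r_j$ of $X_t$ and is disjoint from $X[0,t]$. Let $\tau_Q$ be the first time at which $X$ is in $Q$ and which is $j$-fresh for all but at most $m$ values of $j$. This is a stopping time. It is finite if $X$ visits $Q$ and (i) holds.

Suppose $x$ is within distance $40r_j$ of a $j$-large cluster $D$. Then $D\cap B(x,60r_j)$ contains a path of diameter at least $r_j$, and hence at least $cr_j$ points with distinct values of one coordinate. By (7), its capacity is at least $cr_j/\log n$. By (8), a walk from $x$ hits $D$ before leaving $B(x,160r_j)$ with probability at least $c/\log n$.

Iterate this bound with the strong Markov property. Except with probability $e^{-c\log^2n}$, the points within distance $40r_j$ of $D$ that $X$ visits before hitting $D$ are covered by $\lceil\log^3n\rceil$ balls of radius $160r_j$.

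There are only polynomially many relevant pairs $(j,D)$. So by (9), except with probability $e^{-c\log^2n}$, each $(j+1)$-cube meeting $B(0,n\log n)$ contains at most $C\log^5n$ $j$-cubes that are visited at a $j$-fresh time.

Now count the cubes with $\tau_Q<\infty$ from the largest scale down. There are $n^{3\eta+o(1)}$ relevant $k$-cubes, and at most $2^k$ choices for the set of exceptional indices. Passing from a $(j+1)$-cube to a $j$-cube gives at most $L^3$ choices if $j$ is exceptional, and at most $C\log^5n$ otherwise. Hence

$$\sum_{Q\in\mathcal Q}\mathbb P(\tau_Q<\infty)\le n^{3\eta+o(1)}L^{3m}.\tag{10}$$

**Step 4: the future of the walk violates (ii).** Split $X$ after $\tau_Q$ into stages around $z_Q$. By (9), at most $\log^2n$ clusters contain a thick $j$-crossing around $z_Q$. Given the past, stage $j$ misses any particular one with probability at most $L^{-\delta}$. So, given $\tau_Q<\infty$, property (ii) has probability at most

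$$2^k(L^{-\delta}\log^2n)^{k/4}.$$

Multiply by (10) and use $3m\le\delta k/8$. The probability we need to bound is at most

$$n^{3\eta+o(1)}L^{-\delta k/8}\le n^{3\eta-\delta/32+o(1)}.$$

Since $3\eta<\delta/32$, this completes the proof. ∎

## 6. Proof of Theorem 2

Fix $t_0>0$. Let $\mathcal W$ be the $\sigma$-finite law on $C([0,t_0],\mathbb R^3)$ of Brownian motion started from Lebesgue measure.

**Lemma 10.** *If $\mathcal W(A)>0$ and $\mathcal W(A')>0$, then some $\alpha\in A$ and $\beta\in A'$ have disjoint ranges.*

*Proof.* We may assume that all paths in $A\cup A'$ stay in one bounded ball. Take $\mathcal I,\mathcal I'$ from Proposition 7. The trajectories of $\mathcal I$ that hit $B(0,n)$, followed from their first entrance, form a Poisson family of walks with mean size of order $\log n$.

Use strong approximation [LL, Chapters 3 and 7] independently for each such walk $X$. This gives a Brownian motion $W$ started at $X_0/n$ such that, with probability $1-o(1)$,

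$$\sup_{t\le t_0+1}\big|W_t-X_{\lfloor3n^2t\rfloor}/n\big|\le n^{-2/5}.$$

Since $|W_0|\le1$, the path $(W_{1+t})_{t\le t_0}$ lies in $A$ with probability bounded below uniformly in $n$. So with probability tending to one, some walk has both properties. The same holds for $\mathcal I'$ and $A'$.

The corresponding pieces of the two walks lie in $B(0,n\log n)$. By Proposition 7, with probability tending to one, the two Brownian pieces are at distance at least $n^{-1/3}-2n^{-2/5}>0$. ∎

**Lemma 11.** *Let $\mu,\nu$ be probability measures on $C([0,\infty),\mathbb R^3)$, each absolutely continuous with respect to Wiener measure from some point. Let $0<\varepsilon<1$. There are countable convex decompositions with the same weights,*

$$\mu=\sum_lc_l\mu_l,\qquad\nu=\sum_lc_l\nu_l,$$

*and Borel sets $A_l,A'_l$ carrying $\mu_l,\nu_l$, such that $\alpha[\varepsilon,1/\varepsilon]\cap\beta[\varepsilon,1/\varepsilon]=\emptyset$ for all $\alpha\in A_l$ and $\beta\in A'_l$.*

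*Proof.* Let $\mu'\le\mu$ and $\nu'\le\nu$ be nonzero. Restrict paths to $[\varepsilon,1/\varepsilon]$ and shift time. The image measures are absolutely continuous with respect to $\mathcal W$, so their topological supports have positive $\mathcal W$-measure.

Lemma 10 gives two paths with disjoint ranges, one in each support. Take sufficiently small uniform neighbourhoods of them. These have positive measure, and every path in one is disjoint from every path in the other. We can therefore subtract from $\mu'$ and $\nu'$ measures of equal positive mass carried by these neighbourhoods. Exhaustion finishes the proof. ∎

**Proof of Theorem 2.** Enumerate the triples $(i,j,\varepsilon)$ with $i<j$ and $\varepsilon\in\{1/2,1/3,\dots\}$. We construct random probability measures $\mu^i_t$ for $t=0,1,2,\dots$. Let $\mu_0^i$ be Wiener measure from $x_i$.

At step $t$, take the $t$th triple $(i,j,\varepsilon)$ and apply Lemma 11 to $\mu^i_{t-1}$ and $\mu^j_{t-1}$. Choose the index $l$ with probability $c_l$, and replace these two measures by their $l$th components. Leave all other measures unchanged.

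Let $h_t$ be the history of the first $t$ choices. It takes countably many values. For each $i$, the sequence $(\mu^i_t)_t$ is a martingale, and $\mu_t^i$ has a density $f^i_{h_t}$ with respect to $\mu_0^i$.

Define a joint law of $W^i$ and the whole history as follows. First sample $W^i$ from $\mu^i_0$. Then give each finite history $h$ the conditional probability $\mathbb P(h)f^i_h(W^i)$. By the martingale property, these probabilities are almost surely consistent. The history has its original law, and $W^i$ has conditional law $\mu^i_t$ given $h_t$.

Now sample one history and, given it, sample the $W^i$ independently from these joint laws. Each $W^i$ is a Brownian motion from $x_i$. For each triple $(i,j,\varepsilon)$, the paths $W^i$ and $W^j$ lie almost surely in the sets $A_l$ and $A_l'$ chosen at the corresponding step. So they have disjoint ranges on $[\varepsilon,1/\varepsilon]$. There are countably many triples, and the theorem follows. ∎

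## 7. What remains open

Our couplings use information about entire paths, and we do not address the question in [BK] about Markovian couplings. The symmetry $\psi\mapsto2a-\psi$ provides only two sides, and we do not know whether Theorem 3 extends to three or more interlacements.
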